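\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,fullpage,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{claim}[theorem]{Claim}
\newtheorem*{mainthm}{Main Theorem}
\newtheorem*{corA}{Corollary A}
\newtheorem*{corB}{Corollary B}
\newtheorem*{thmC}{Theorem C}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\newcommand{\m}{\mathfrak{m}}
\newcommand{\fx}{\mathfrak{x}}
\newcommand{\fu}{\mathfrak{u}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\bF}{\mathbb{F}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bZ}{\mathbb{Z}}
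\newcommand{\RG}{\mathbb{R}\Gamma}
\newcommand{\Lotimes}{\otimes^{\mathbb{L}}}
\newcommand{\adj}[1]{\widetilde{#1}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\Jac}{Jac}
\DeclareMathOperator{\Hom}{Hom}

\title{Lipman's conjectures on adjoint ideals in positive and mixed characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $I$ be an ideal of analytic spread $\ell$ in a regular local ring $R$, and let $\adj{I}$ be its adjoint, or multiplier, ideal. Lipman conjectured that $\adj{I^{n+1}}=I\adj{I^n}$ for all $n\geq \ell-1$, a strong form of the Brian\c{c}on-Skoda theorem. We show that this fails in every regular local ring of dimension at least four and positive residue characteristic, already for three-generated ideals, and that no bound on $n$ depending only on $R$ repairs it. For excellent $R$, the conjecture holds exactly when $\dim R\leq 3$ or $R\supseteq\bQ$. The examples are built from the rational points of the projective plane over $\bF_p$. For the positive cases, we pass between ideal containments and cohomology by means of the exact Buchsbaum-Eisenbud complex on a blowup, as in the work of Ma, McDonald, R.G., and Schwede.

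We also show that Lipman's vanishing conjecture and the subadditivity formula for adjoints hold in excellent regular local rings of dimension three, and that both are false in dimension four, in positive and in mixed characteristic.
\end{abstract}

\maketitle

\section{Introduction}

Let $(R,\m)$ be a regular local ring and let $I$ be a nonzero ideal of analytic spread $\ell$. The Brian\c{c}on-Skoda theorem \cite{BS,LS} says that $\overline{I^{n+\ell-1}}\subseteq I^n$ for all $n\geq 1$. In 1994, Lipman \cite{Lip94} attached to $I$ an ideal $\adj{I}\supseteq\overline{I}$, its \emph{adjoint}, which on a smooth complex variety is the multiplier ideal of $I$. He sharpened the containment above to $\adj{I^{n+\ell-1}}\subseteq I^n$, and he proposed an equality that would explain it.

\begin{conjecture}[{\cite[(1.6)]{Lip94}}]\label{conj.Skoda}
We have $\adj{I^{n+1}}=I\,\adj{I^n}$ for all $n\geq\ell-1$.
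\end{conjecture}

Lipman deduced this from a second conjecture. Call $Y\to\Spec R$ a \emph{principalization} of $I$ if it is a finite composition of blowups along regular nowhere dense centers and $I\cO_Y$ is invertible. Write $\omega_Y$ for its relative canonical sheaf.

\begin{conjecture}[Vanishing conjecture, {\cite[(2.2)]{Lip94}}]\label{conj.Vanishing}
If $Y$ is a principalization of $I$, then $H^i(Y,I\omega_Y)=0$ for all $i>0$.
\end{conjecture}

For rings essentially of finite type over a field of characteristic zero, Cutkosky proved Conjecture~\ref{conj.Vanishing} in an appendix to \cite{Lip94}. In that setting Conjecture~\ref{conj.Skoda} has become a basic tool under the name of Skoda's theorem, see \cite[Section 9.6]{Laz}. Murayama's vanishing theorem \cite{Mur} extends both statements to excellent regular local rings containing $\bQ$. With no assumption on the characteristic, Lipman proved both conjectures in dimension two \cite{Lip94} and for finitely supported ideals \cite{Lip08}, and H\"ubl-Swanson \cite{HS} computed the adjoints of generalized monomial ideals. The analog of Conjecture~\ref{conj.Skoda} for test ideals in characteristic $p>0$ is also a theorem \cite{HY,HT}. As far as we know, the two conjectures themselves have remained open in positive and mixed characteristic.

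Our main result is that Conjecture~\ref{conj.Skoda} fails in \emph{all} such rings from dimension four on, and that it fails by an arbitrarily large margin.

\begin{mainthm}[Theorem~\ref{thm.Main}]
Let $(R,\m)$ be a regular local ring with $\dim R\geq 4$ whose residue field has characteristic $p>0$. For every integer $n_0\geq 1$, there are an ideal $I$ and an integer $n\geq n_0$ such that
\[
\adj{I^{n+1}}\neq I\,\adj{I^n}.
\]
One can take $I$ to be generated by three elements. One can instead take $I$ to be $\m$-primary and integrally closed.
\end{mainthm}

The ring may be ramified or non-excellent, and its residue field may be finite. Combining this with a vanishing theorem in dimension three, we determine the excellent rings for which Lipman's prediction is correct.

\begin{corA}[Corollary~\ref{cor.Classification}]
For an excellent regular local ring $R$, the following are equivalent.
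\begin{enumerate}
\item Conjecture~\ref{conj.Skoda} holds for all nonzero ideals of $R$.
\item There is an integer $n_0$ such that $\adj{I^{n+1}}=I\,\adj{I^n}$ for all nonzero ideals $I$ and all $n\geq n_0$.
\item Either $\dim R\leq 3$ or $R\supseteq\bQ$.
\end{enumerate}
\end{corA}

The number of generators is also as small as one could expect: Conjecture~\ref{conj.Skoda} holds for every ideal of analytic spread two that has a principalization, see Proposition~\ref{prop.SpreadTwo}. For the vanishing conjecture, the dividing line is again between dimensions three and four.

\begin{corB}[Theorems~\ref{thm.VanishingThree} and \ref{thm.NonVanishing}]
Conjecture~\ref{conj.Vanishing} holds for excellent regular local rings of dimension at most three. For every prime $p$ it fails in both
\[
\bF_p[x_0,x_1,x_2,z]_{(x_0,x_1,x_2,z)}\qquad\text{and}\qquad \bZ[x_1,x_2,z]_{(p,x_1,x_2,z)}.
\]
In each of these rings there is a three-generated ideal $J$ with a principalization $Y$ such that $H^1(Y,J\omega_Y)\neq 0$.
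\end{corB}

A third problem about adjoints is whether they are \emph{subadditive}, that is, whether $\adj{I_1I_2}\subseteq\adj{I_1}\,\adj{I_2}$. This was proved over $\mathbb{C}$ by Demailly-Ein-Lazarsfeld \cite{DEL}, in dimension two by Takagi-Watanabe \cite{TW}, and for generalized monomial ideals in \cite{HS}, where the general case is left open. Our methods answer this as well.

\begin{thmC}[Theorems~\ref{thm.SubadditiveThree} and \ref{thm.NotSubadditive}]
Adjoints are subadditive in every excellent regular local ring of dimension at most three. They are not subadditive in any regular local ring of dimension at least four that has characteristic $p>0$ or is unramified of mixed characteristic.
\end{thmC}

We do not settle subadditivity for all ramified rings, see Question~\ref{q.Ramified}.

\subsection{Strategy of the proof and its sources}

Corollaries~A and~B use a complex from the proof of the Brian\c{c}on-Skoda theorem by Ma, McDonald, R.G., and Schwede \cite{MMRS}. They observe that a twist of the Buchsbaum-Eisenbud complex of $J^k$ becomes exact on the blowup of $J$, with no vanishing theorem required. For $k=1$ this is the Koszul complex that Lipman used to link his two conjectures. Tensoring with $\omega_Y$ shows that the failure of the equality $\adj{J^{n+k}}=J^k\adj{J^n}$ is governed, for all $k$ at once, by a few cohomology groups (Proposition~\ref{prop.BE}). In low dimension we show that these groups vanish. In higher dimension we use exactness in the opposite way, as a source of nonzero cohomology classes.

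For the Main Theorem we work first on a blowup of $\bP^2$. There an exact Koszul complex yields a Cayley-Bacharach relation on a finite set $Z$, in a degree far above what Nadel vanishing would allow in characteristic zero. We then write down an ideal $J$ such that the lowest order terms of $\adj{J^n}$ have to vanish at all points of $Z$ but one. For small $n$ the relation makes them vanish at the last point too, and for large $n$ we exhibit an element for which they do not. Only initial forms enter this argument, which is why it applies in mixed characteristic. Finally, the Buchsbaum-Eisenbud complex for a large value of $k$ turns the resulting inequality of ideals into a nonzero class in $H^1(Y,J\omega_Y)$.

Several ingredients have precedents. The blowup of the plane at all of its $\bF_q$-points was studied by Langer \cite{Lan}, and Cascini-Tanaka \cite{CT} showed that it violates Kawamata-Viehweg vanishing. Omitting one of these points is a device from the containment problem for symbolic powers \cite{HaSe}. The Cayley-Bacharach property of the zero scheme of a section of a vector bundle is due to Griffiths-Harris \cite{GH}, and Ein-Lazarsfeld \cite{EL} approach it through Koszul complexes on a blowup. Our use of one extra variable to produce fractional coefficients is modeled on Musta\c{t}\u{a}'s summation formula \cite{Mus}.

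\section{Adjoint ideals and the Buchsbaum-Eisenbud complex}

Throughout the paper, $(R,\m,\Bbbk)$ is a regular local ring of dimension $d$ with fraction field $K$. For a regular local ring $S$ we write $\ord_S$ for its order function.

\subsection{Prime divisors and log discrepancies}

We refer to \cite{Lip94,HS} for this material. A \emph{prime divisor} of $R$ is the normalized valuation $v$ of a discrete valuation ring $R_v$ that lies between $R$ and $K$ and is essentially of finite type over $R$. If $S$ is any regular local ring between $R$ and $K$ that is essentially of finite type over $R$, let $\Jac_{S/R}$ be the zeroth Fitting ideal of $\Omega_{S/R}$. It is a nonzero principal ideal. The \emph{log discrepancy} of $v$ is $A_R(v)=1+v(\Jac_{R_v/R})$, and the adjoint of a nonzero ideal $I$ is
\[
\adj{I}=\{h\in R \mid v(h)+A_R(v)>v(I)\text{ for every prime divisor $v$ of $R$}\}.
\]
We put $A_R(cv)=cA_R(v)$ for rational $c>0$, so the defining inequality also holds for multiples of prime divisors. It is immediate that adjoints preserve inclusions and that $I_1\adj{I_2}\subseteq\adj{I_1I_2}$.

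\begin{lemma}\label{lem.Discrepancy}
Let $S$ be as above.
\begin{enumerate}
\item[(a)] If $S\subseteq R_v$, then $A_R(v)=A_S(v)+v(\Jac_{S/R})$. If $S$ is a local ring of the blowup of $c$ members of a regular system of parameters of $R$, and $t$ defines the exceptional divisor, then $\Jac_{S/R}=t^{c-1}S$.
\item[(b)] If $S\subseteq R_v$ and $s_1,\dots,s_e$ is part of a regular system of parameters of $S$, then $A_S(v)\geq\sum v(s_i)$.
\item[(c)] Assign positive rational weights $w_i$ to a regular system of parameters $s_1,\dots,s_e$ of $S$. There is a multiple $v$ of a prime divisor with $v(s_i)=w_i$ such that each ideal $\{f\in S\mid v(f)\geq\tau\}$ is generated by the monomials of weight at least $\tau$. It satisfies $A_S(v)=\sum w_i$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (a) is the multiplicativity of Jacobian ideals \cite{LS,Lip94} together with the usual computation on a chart of a blowup. Part (c) describes the \emph{monomial valuation} with the given weights, see \cite{HS}.

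For (b), localize at the center of $v$ and discard the $s_i$ that become units. Extend the rest to a regular system of parameters $s_1,\dots,s_e$, ordered so that $v(s_1)$ is minimal. If $e=1$ then $S=R_v$ and we have equality. Otherwise let $S'$ be the quadratic transform of $S$ along $v$. The nonunits among $s_1,s_2/s_1,\dots,s_e/s_1$ are part of a regular system of parameters of $S'$, and $A_S(v)=A_{S'}(v)+(e-1)v(s_1)$. Since $R_v$ is reached after finitely many quadratic transforms \cite[Proposition 3]{Abh}, the result follows by induction.
\end{proof}

In the setting of (c), let $S''$ be the quotient of $S$ by some of the $s_i$, and assume that the remaining $s_i$ all have weight one. The description of the valuation ideals gives
\begin{equation}\label{eq.Restrict}
v(f)\leq\ord_{S''}(f)\qquad\text{for all } f\in S.
\end{equation}

\subsection{Principalizations}

Let $\pi:Y\to\Spec R$ be a principalization of $I$. We view $\omega_Y\cong\pi^!R$ as the inverse of the Jacobian ideal sheaf, a subsheaf of $K$. Then
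\begin{equation}\label{eq.Principalization}
\adj{I^n}=H^0(Y,I^n\omega_Y)\ \text{ for } n\geq 0,\qquad\text{and}\qquad H^i(Y,\omega_Y)=0\ \text{ for } i>0.
\end{equation}
The first equality is \cite[(1.3.1)]{Lip94}. The second follows by duality from $\RG(Y,\cO_Y)=R$, which can be checked one blowup at a time. Our Main Theorem does not use principalizations. For the other results the following supply is enough.

\begin{lemma}\label{lem.Exists}
Let $(B,\m_B)$ be an excellent regular local ring of dimension at most three, and let $R=B[z_1,\dots,z_m]_{(\m_B,z_1,\dots,z_m)}$ with $m\geq 0$. Every nonzero ideal of $R$ generated by products of elements of $B$ with monomials in the $z_i$ has a principalization.
\end{lemma}

\begin{proof}
Fix finitely many nonzero generators of this form, and let $a\in B$ be the product of their coefficients. By embedded resolution for excellent schemes of dimension at most two \cite{CJS}, there is a composition $W\to\Spec B$ of blowups along regular centers on which the divisor of $a$ has simple normal crossings support. On $W\times_B R$ the divisors of all the generators are then supported on one simple normal crossings divisor $\sum E_i$.

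It remains to principalize a monomial ideal, which is standard. By induction it suffices to treat $\cO(-D)+\cO(-D')$ with $D,D'$ supported on $\sum E_i$. Write $D-D'=\sum m_iE_i$. The ideal is invertible unless $E_i$ meets $E_j$ for some pair with $m_i>0>m_j$. Blow up $E_i\cap E_j$ for such a pair with $m_i-m_j$ maximal. This separates $E_i$ from $E_j$. The new component has coefficient $m_i+m_j$, which lies strictly between $m_j$ and $m_i$, so every new offending pair has a smaller difference. Hence the process terminates.
\end{proof}

\subsection{The exact complex on a blowup}

Let $J=(f_1,\dots,f_\ell)$, and let $W$ be an $R$-scheme on which $L=J\cO_W$ is invertible. For each $k\geq 1$, \cite[Section 2.2]{MMRS} constructs from the Buchsbaum-Eisenbud complex \cite{BE} an exact complex of locally free sheaves
\begin{equation}\label{eq.BE}
0\to\cO_W^{\oplus b_\ell}\to L^{\oplus b_{\ell-1}}\to\cdots\to (L^{\ell-1})^{\oplus b_1}\to L^{\ell+k-1}\to 0,
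\end{equation}
whose last map is given by the monomials of degree $k$ in $f_1,\dots,f_\ell$. The ranks $b_i$ depend on $k$. What matters for us is that the twists do not, apart from the last one.

\begin{proposition}\label{prop.BE}
Let $\cF$ be a quasi-coherent sheaf on $W$ and let $n$ be an integer. If $H^i(W,\cF\otimes L^{n-i})=0$ for $1\leq i\leq\ell-1$, then the monomials of degree $k$ in the $f_j$ define a surjection
\[
H^0(W,\cF\otimes L^n)^{\oplus b_1}\to H^0(W,\cF\otimes L^{n+k})
\]
for every $k\geq 1$. In particular, if $Y$ is a principalization of $J$, if $n\geq\ell-1$, and if $H^i(Y,J^{n-i}\omega_Y)=0$ for $1\leq i\leq\ell-1$, then $\adj{J^{n+k}}=J^k\adj{J^n}$ for every $k\geq 1$.
\end{proposition}

\begin{proof}
The complex \eqref{eq.BE} is locally split, so it stays exact after tensoring with $\cF\otimes L^{n-\ell+1}$. The term of rank $b_{i+1}$ becomes a sum of copies of $\cF\otimes L^{n-i}$. Breaking the complex into short exact sequences, we find that the kernel of its last map has no $H^1$. For the final assertion take $\cF=\omega_Y$ and use \eqref{eq.Principalization}.
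\end{proof}

\section{Counterexamples in dimension at least four}\label{sec.Main}

\subsection{A configuration in the plane}\label{subsec.Plane}

Fix a prime $p$ and a positive integer $r$ that is divisible by $p+1$ and not by $p$. Two integers will appear throughout:
\[
\delta=\frac{2r(p^2+p+1)}{p+1},\qquad \rho=(2p+1)r-\delta=\frac{p-1}{p+1}\,r.
\]
Choose a basis $\epsilon_0=1,\epsilon_1,\epsilon_2$ of $\bF_{p^3}$ over $\bF_p$, and define forms $\Phi_i\in\bF_p[X_0,X_1,X_2]$ of degree $r$ by
\[
(X_0\epsilon_0+X_1\epsilon_1+X_2\epsilon_2)^r=\Phi_0\epsilon_0+\Phi_1\epsilon_1+\Phi_2\epsilon_2.
\]
Over $\overline{\bF}_p$ we can use the coordinates $V_j=\sum_i\epsilon_i^{p^j}X_i$ for $j=0,1,2$. In these coordinates $\phi=[\Phi_0:\Phi_1:\Phi_2]$ is the map $[V_j]\mapsto[V_j^r]$. Thus $\phi:\bP^2\to\bP^2$ is a finite morphism, and it restricts to an \'etale endomorphism of the torus $T=\{V_0V_1V_2\neq 0\}$. The set $\bP^2(\bF_p)=\bF_{p^3}^\times/\bF_p^\times$ is a subgroup of $T$. Therefore
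\[
Z=\phi^{-1}\big(\bP^2(\bF_p)\big)
\]
is a reduced finite subgroup of $T$ of order $|Z|=r^2(p^2+p+1)$. It is defined over $\bF_p$, and its identity element is $P_0=\{X_1=X_2=0\}$.

For each of the $p^2+p+1$ lines $\lambda$ defined over $\bF_p$, let $C_\lambda=\phi^{-1}(\lambda)$. This curve has an equation $\sum_j a^{p^j}V_j^r=0$ with $a\in\bF_{p^3}^\times$, so it is smooth of degree $r$. Two distinct curves $C_\lambda$ meet only at points of $Z$, where they are transverse because $\phi$ is \'etale there. Every point of $Z$ lies on exactly $p+1$ of them. So $\frac{2}{p+1}\sum C_\lambda$ has degree $\delta$ and has multiplicity two along $Z$.

\begin{lemma}\label{lem.CB}
Let $F$ be a form of degree at most $\delta+\rho-3$ over a field of characteristic $p$. If $F$ vanishes on $Z\setminus\{P_0\}$, then $F$ vanishes at $P_0$.
\end{lemma}

\begin{proof}
We may assume that the field is algebraically closed. After multiplying by a power of $X_0$, we may also assume that $F$ has degree $j=(2p+1)r-3$. Define a vector bundle $\cE$ of rank two by
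\[
0\to\cO((p-1)r)\xrightarrow{(\Phi_0,\Phi_1,\Phi_2)}\cO(pr)^{\oplus 3}\to\cE\to 0.
\]
Then $\det\cE=\cO(j+3)$ and $H^0(\bP^2,\cE^\vee)=0$. The triple $(\Phi_0^p,\Phi_1^p,\Phi_2^p)$ gives a section $s$ of $\cE$. Its zero scheme is cut out by the forms $\Phi_a\Phi_b^p-\Phi_a^p\Phi_b$, so it equals $Z$.

Let $\nu:\Sigma\to\bP^2$ be the blowup of $Z$, with exceptional divisor $G$. On $\Sigma$ the section $s$ of $\nu^*\cE(-G)$ has no zeros, so its Koszul complex is exact. Locally this is \eqref{eq.BE} with $\ell=2$ and $k=1$. Tensoring with $\omega_\Sigma=\nu^*\cO(-3)\otimes\cO(G)$ gives
\[
0\to\omega_\Sigma\to\nu^*\cE(-3)\to\nu^*\cO(j)\otimes\cO(-G)\to 0.
\]
By Serre duality, $H^2(\Sigma,\omega_\Sigma)\neq 0$ and $H^2(\Sigma,\nu^*\cE(-3))=H^2(\bP^2,\cE(-3))=0$. Hence the last term has nonzero $H^1$, which says that $H^1(\bP^2,\mathcal{I}_Z(j))\neq 0$. In other words, the restriction map $H^0(\bP^2,\cO(j))\to H^0(Z,\cO_Z(j))$ is not surjective.

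The group $Z$ acts on $\bP^2$ by linear automorphisms, and it acts transitively on itself. If $F(P_0)\neq 0$, then for each point of $Z$ some translate of $F$ is nonzero at that point and zero at all the others. The restriction map would then be surjective, a contradiction.
\end{proof}

\begin{remark}
For a configuration with the same incidences over $\mathbb{C}$, Nadel vanishing would give $H^1(\mathcal{I}_Z(j))=0$ for $j>\delta-3$. Thus $\rho$ measures the failure of vanishing. Pulling back by $\phi$ serves to make $\rho$ as large as we please.
\end{remark}

\subsection{Lifting the configuration}\label{subsec.Lift}

Assume now that $d\geq 4$ and that $\Bbbk$ has characteristic $p$. Fix a regular system of parameters
\[
x_0,\ x_1,\ x_2,\ z,\ y_1,\dots,y_{d-4}
\]
of $R$. Set $\fx=(x_0,x_1,x_2)$ and $y=y_1\cdots y_{d-4}$, with $y=1$ when $d=4$. A \emph{lift} of a form in $\bF_p[X_0,X_1,X_2]$ is an element of $R$ obtained by lifting its coefficients to $\bZ$ and substituting $x_i$ for $X_i$. Let $c_\lambda$ be a lift of an equation of $C_\lambda$, and put $b=\prod_\lambda c_\lambda$.

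The closed fiber of the blowup of $\fx$ is $\bP^2_\Bbbk$. Let $P$ be a point of $\bP^2_\Bbbk$, not necessarily closed, and let $S$ be the local ring of the blowup at $P$. Choose $t\in\{x_0,x_1,x_2\}$ generating $\fx S$. Then $\Jac_{S/R}=t^2S$, the elements $t,z,y_1,\dots,y_{d-4}$ are part of a regular system of parameters of $S$, and
\[
S/(t,z,y_1,\dots,y_{d-4})=\cO_{\bP^2_\Bbbk,P}.
\]
If $f$ is a lift of a form $F$ of degree $e$, then $f/t^e$ lies in $S$ and reduces to a local equation of $F$ at $P$.

\begin{lemma}\label{lem.LC}
Every prime divisor $v$ of $R$ satisfies
\[
v(z)+v(y)+\tfrac{2}{p+1}v(b)\ \leq\ A_R(v)+(\delta-3)\,v(\fx).
\]
\end{lemma}

\begin{proof}
The center of $v$ on the blowup of $\fx$ specializes to a closed point $P\in\bP^2_\Bbbk$. With $S$ and $t$ as above, we have $S\subseteq R_v$ and $v(t)=v(\fx)$. Put $c'_\lambda=c_\lambda/t^r$. The curves $C_\lambda$ are smooth and pairwise transverse. So for $\lambda\neq\lambda'$, the nonunits among $t,z,y_1,\dots,y_{d-4},c'_\lambda,c'_{\lambda'}$ are part of a regular system of parameters of $S$. Lemma~\ref{lem.Discrepancy}(a) and (b) give
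\[
v(c'_\lambda)+v(c'_{\lambda'})\leq A_R(v)-3v(t)-v(z)-v(y).
\]
At most $p+1$ of the $c'_\lambda$ are nonunits. Choose $p+1$ indices that include these, and average the inequality over all pairs of them. The left side becomes $\frac{2}{p+1}\sum_\lambda v(c'_\lambda)=\frac{2}{p+1}v(b)-\delta v(t)$.
\end{proof}

\subsection{The main result}

\begin{theorem}\label{thm.Main}
Let $(R,\m)$ be a regular local ring of dimension $d\geq 4$ and residue characteristic $p>0$, and let $n_0\geq 1$. There are a three-generated ideal $J$ and integers $q>n_0$ and $w>0$ with the following property. If $I$ is any ideal with $J\subseteq I\subseteq\overline{J+\m^w}$, then
\[
\adj{I^q}\neq I^{q-n}\,\adj{I^n}\qquad\text{for all } 1\leq n\leq n_0.
\]
In particular, $\adj{I^{n+1}}\neq I\,\adj{I^n}$ for some $n$ with $n_0\leq n<q$.
\end{theorem}

\begin{proof}
We begin by defining $J$. Given $r$ as in Section~\ref{subsec.Plane}, let $\sigma$ be the least integer with $p^\sigma>|Z|$. Since $\sigma$ grows logarithmically with $r$ and $\rho$ grows linearly, we can fix $r$ such that
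\begin{equation}\label{eq.Margin}
(n_0+1)\sigma\leq\rho.
\end{equation}
There are $p^\sigma+1$ lines through $P_0$ defined over $\bF_{p^\sigma}$, so one of them contains no other geometric point of $Z$. Let $U\in\bF_p[X_0,X_1,X_2]$ be the norm from $\bF_{p^\sigma}$ of its equation. As $Z$ is Galois stable, $U$ is a form of degree $\sigma$ that vanishes at $P_0$ and nowhere else on $Z$. Let $q>n_0$ be a power of $p$ such that all geometric points of $Z$ are defined over $\bF_q$. Then
\[
\Gamma=X_0^{\sigma q}-X_0^\sigma U^{q-1}
\]
vanishes on $Z\setminus\{P_0\}$ and on the line $X_0=0$, and it does not vanish at $P_0$.

Let $u$ be a lift of $U$. Put $\fu=(x_0^\sigma,u)$ and $\gamma=x_0^{\sigma q}-x_0^\sigma u^{q-1}\in\fu^q$. Let $M=\delta+\sigma+d$, and let $N$ be a multiple of $q(p+1)$ so large that
\[
\theta:=\frac{\sigma+d-4}{N}<\frac1q.
\]
We set
\begin{equation}\label{eq.J}
g=b^{2N/(p+1)}\,\gamma^{N/q}\,y^{N-1},\qquad J=(z^Ng)+x_0^{MN}\fu,\qquad w=2MN+\sigma.
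\end{equation}
Fix an ideal $I$ with $J\subseteq I\subseteq\overline{J+\m^w}$. For $n\geq 1$ put
\[
a_n=M(nN-1),\qquad e_n=a_n+(n+1)\sigma+\delta-3.
\]

\begin{claim}\label{claim.Lower}
The element $h=x_0^{a_q+\sigma+\delta-3}\gamma$ lies in $\adj{J^q}$, and hence in $\adj{I^q}$.
\end{claim}

\begin{proof}[Proof of claim]
Let $v$ be a prime divisor. If $v(x_0)=0$, then $v(J)=0$ and there is nothing to check. So assume that $v(x_0)>0$. The minimum of two numbers is at most any weighted average of them, so
\begin{align*}
q\,v(J)&\leq\tfrac1N v(z^Ng)+\big(q-\tfrac1N\big)v(x_0^{MN}\fu)\\
&\leq\Big[v(z)+v(y)+\tfrac{2}{p+1}v(b)\Big]+\Big[\tfrac1q v(\gamma)+\big(q-\tfrac1N\big)v(\fu)\Big]+a_q\,v(x_0).
\end{align*}
By Lemma~\ref{lem.LC}, the first bracket is at most $A_R(v)+(\delta-3)v(x_0)$. Since $\gamma\in\fu^q$, we have $(q-1)v(\fu)\leq(1-\frac1q)v(\gamma)$. Also $v(\fu)\leq\sigma v(x_0)$. So the second bracket is at most $v(\gamma)+(1-\frac1N)\sigma v(x_0)$. Altogether,
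\[
q\,v(J)\leq A_R(v)+v(h)-\tfrac{\sigma}{N}v(x_0)<A_R(v)+v(h).\qedhere
\]
\end{proof}

Let $R_0=R/(z,y_1,\dots,y_{d-4})$. This is a regular local ring with associated graded ring $\Bbbk[X_0,X_1,X_2]$.

\begin{claim}\label{claim.Upper}
Let $1\leq n\leq n_0$, and let $f\in\adj{I^n}$ have nonzero image in $R_0$. Let $e$ be the order of this image and $F$ its initial form. Then $e\geq e_n$, and if $e=e_n$ then $F(P_0)=0$.
\end{claim}

\begin{proof}[Proof of claim]
We test $f$ at three kinds of points $P\in\bP^2_\Bbbk$. To each we attach its codimension $\kappa$ and a number $\mu$:
\begin{enumerate}
\item[(i)] the generic point of $\bP^2_\Bbbk$, with $\kappa=0$ and $\mu=0$;
\item[(ii)] the generic point of the line $X_0=0$, with $\kappa=1$ and $\mu=\frac1q$;
\item[(iii)] any point of $Z_\Bbbk\setminus\{P_0\}$, with $\kappa=2$ and $\mu=2+\frac1q$.
\end{enumerate}
Let $\chi=1$ if $X_0$ vanishes at $P$, and let $\chi=0$ otherwise. Take $S$ and $t$ as in Section~\ref{subsec.Lift}. In cases (ii) and (iii), $\gamma/t^{\sigma q}$ is a nonunit of $S$. In case (iii), so are $p+1$ of the elements $c_\lambda/t^r$. In all cases we get
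\[
\ord_S(g)\geq\beta:=N(\delta+\sigma+\mu)+(N-1)(d-4),\qquad
\ord_S(x_0^{MN}\fu)\geq\alpha:=MN(1+\chi)+\sigma.
\]
Put $\zeta=(\alpha-\beta)/N$. Since $\mu\leq 3$, we have $\zeta\geq M-(\delta+\sigma+3)-(d-4)=1$.

Extend $t,z,y_1,\dots,y_{d-4}$ by $\kappa$ further elements to a regular system of parameters of $S$. Let $v$ be the monomial valuation that gives $z$ weight $\zeta$ and gives the other $d-3+\kappa$ parameters weight one. Then $v\geq\ord_S$ on $S$. It follows that $v(z^Ng)\geq N\zeta+\beta=\alpha$, that $v(x_0^{MN}\fu)\geq\alpha$, and that $v(\m^w)\geq w\geq\alpha$. Hence $v(I)\geq\alpha$. By Lemma~\ref{lem.Discrepancy},
\[
A_R(v)=2+\zeta+(d-3+\kappa).
\]
Because $f\in\adj{I^n}$, we obtain
\[
v(f)>n\alpha-A_R(v)=\big(n-\tfrac1N\big)\alpha+\tfrac{\beta}{N}-(d-1+\kappa)=e_n+a_n\chi+\mu-\kappa-\theta.
\]
On the other hand, the image of $f$ in $S/(z,y_1,\dots,y_{d-4})$ is $t^e$ times an element whose reduction modulo $t$ is a local equation of $F$. By \eqref{eq.Restrict}, $v(f)\leq e+\mult_PF$. Therefore
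\begin{equation}\label{eq.Key}
(e-e_n)+\mult_PF>a_n\chi+\mu-\kappa-\theta.
\end{equation}

In case (i), \eqref{eq.Key} reads $e-e_n>-\theta$, so $e\geq e_n$. Assume from now on that $e=e_n$, and recall that $\theta<\frac1q$. In case (ii), \eqref{eq.Key} gives $\mult_PF>a_n-1$, so $F=X_0^{a_n}F'$ for a form $F'$. In case (iii) it gives $\mult_PF>a_n\chi$, so $F'$ vanishes on $Z\setminus\{P_0\}$. By \eqref{eq.Margin},
\[
\deg F'=(n+1)\sigma+\delta-3\leq\delta+\rho-3.
\]
Lemma~\ref{lem.CB} now shows that $F'(P_0)=0$.
\end{proof}

To finish, fix $1\leq n\leq n_0$. We have $(J+\m^w)R_0\subseteq\m^{MN+\sigma}R_0$, and the ideal on the right is integrally closed. Hence $IR_0\subseteq\m^{MN+\sigma}R_0$. Since $e_q-e_n=(q-n)(MN+\sigma)$, Claim~\ref{claim.Upper} shows that every element of $I^{q-n}\adj{I^n}$ maps into $\m^{e_q}R_0$, and that its class in $\m^{e_q}R_0/\m^{e_q+1}R_0$ is a form vanishing at $P_0$. The class of $h$ is $X_0^{a_q+\sigma+\delta-3}\,\Gamma$, which has degree $e_q$ and does not vanish at $P_0$. So $h\notin I^{q-n}\adj{I^n}$, while $h\in\adj{I^q}$ by Claim~\ref{claim.Lower}.
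\end{proof}

\begin{remark}
We have not tried to make the examples small. The choice $n_0=2$ is enough to contradict Conjecture~\ref{conj.Skoda}. For $p=2$ one can then take $r=165$, for which $\sigma=18$ and $\rho=55$.
\end{remark}

\begin{remark}
Lemma~\ref{lem.LC} is the step that has no analog for test ideals. At a point of $Z$, the union of the curves $C_\lambda$ is \'etale locally given by $s_1^ps_2-s_1s_2^p=0$. This curve has log canonical threshold $\frac{2}{p+1}$. Its equation lies in $(s_1^p,s_2^p)$, so its $F$-pure threshold is at most $\frac1p$.
\end{remark}

\section{The vanishing conjecture}

\subsection{Failure in dimension at least four}

Theorem~\ref{thm.Main} detects a failure only at a very high power of $J$. Since Proposition~\ref{prop.BE} treats all $k$ together, it traces that failure back to the first power.

\begin{theorem}\label{thm.NonVanishing}
Let $R$ and $J$ be as in Theorem~\ref{thm.Main}, with $n_0\geq 2$. Then $H^1(Y,J\omega_Y)\neq 0$ for every principalization $Y$ of $J$.

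In particular, let $B$ be an excellent regular local ring of dimension three and positive residue characteristic, and let $m\geq 1$. Then Conjecture~\ref{conj.Vanishing} fails in $B[z_1,\dots,z_m]_{(\m_B,z_1,\dots,z_m)}$.
\end{theorem}

\begin{proof}
We have $H^2(Y,\omega_Y)=0$ by \eqref{eq.Principalization}. If $H^1(Y,J\omega_Y)$ were also zero, Proposition~\ref{prop.BE} with $\ell=3$, $n=2$ and $k=q-2$ would give $\adj{J^q}=J^{q-2}\adj{J^2}$. This contradicts Theorem~\ref{thm.Main}.

For the second statement, take $x_0,x_1,x_2$ to be a regular system of parameters of $B$, and take $z$ and the $y_i$ to be the variables. The ideal $J$ of \eqref{eq.J} then has a principalization by Lemma~\ref{lem.Exists}.
\end{proof}

\subsection{Dimension three and analytic spread two}

The next proof is a standard reduction to a generic hypersurface section, and the statement may be familiar to experts. We do not know a reference for it.

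\begin{theorem}\label{thm.VanishingThree}
Conjecture~\ref{conj.Vanishing} holds if $R$ is excellent and $\dim R\leq 3$.
\end{theorem}

\begin{proof}
Let $Y$ be a principalization of $I=(f_1,\dots,f_m)$ and put $L=I\cO_Y$. The ring $R'=R[T_1,\dots,T_m]_{\m R[T_1,\dots,T_m]}$ is an excellent regular local ring, faithfully flat over $R$ and of the same dimension. The base change $Y'$ of $Y$ is a principalization of $IR'$, and it suffices to prove the vanishing on $Y'$.

Let $H\subseteq Y'$ be the zero scheme of the section $\sum T_if_i$ of $I\cO_{Y'}$. The zero scheme of the same section on $Y\times\mathbb{A}^m$ is the total space of the vector bundle $\ker(\cO_Y^{\oplus m}\to L)$, and $H$ is a localization of it. So either $H$ is empty, or $H$ is a regular integral divisor whose generic point lies over the generic point of $Y$.

In the second case, $H$ maps properly and birationally onto its image in $\Spec R'$, which has dimension at most two. If the image has dimension at most one, then $H$ is affine. Otherwise $H$ is a desingularization of an excellent normal affine surface, namely the normalization of the image. Grauert-Riemenschneider vanishing holds for such surfaces in every characteristic \cite[Theorem 2.3]{Lip78}. In all cases, then, $H^i(H,\omega_H)=0$ for $i>0$. The theorem follows from \eqref{eq.Principalization} and the adjunction sequence
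\[
0\to\omega_{Y'}\to I\omega_{Y'}\to\omega_H\to 0.\qedhere
\]
\end{proof}

In the next two proofs we use the following reduction. Assume that $I$ is a proper ideal with a principalization $Y$. By \eqref{eq.Principalization}, the ideals $\adj{I^n}$ are compatible with the faithfully flat extension $R\to R[T]_{\m R[T]}$. So in proving Conjecture~\ref{conj.Skoda} for $I$ we may assume that $\Bbbk$ is infinite. Then $I$ has a reduction $J$ with $\ell$ generators. We have $J\cO_Y=I\cO_Y$, so $\adj{J^n}=\adj{I^n}$ for all $n$, and it is enough to show that $\adj{J^{n+1}}=J\adj{J^n}$ for $n\geq\ell-1$.

\begin{corollary}\label{cor.Classification}
The three conditions of Corollary~A are equivalent for every excellent regular local ring.
\end{corollary}

\begin{proof}
Condition (1) implies (2) because $\ell\leq\dim R$. A local ring that does not contain $\bQ$ has positive residue characteristic, so (2) implies (3) by Theorem~\ref{thm.Main}.

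Assume (3). Then every nonzero ideal has a principalization, and Conjecture~\ref{conj.Vanishing} holds. For $\dim R\leq 3$ these facts are Lemma~\ref{lem.Exists} and Theorem~\ref{thm.VanishingThree}. For $R\supseteq\bQ$ the first is Hironaka's theorem \cite{Hir}. The second is a case of \cite[Theorem A]{Mur}, which gives $H^i(Y,\omega_Y\otimes L)=0$ for $i>0$ whenever $Y$ is regular, $Y\to\Spec R$ is proper birational, and $L$ is a globally generated line bundle. Now (1) follows from the reduction above and Proposition~\ref{prop.BE}.
\end{proof}

\begin{proposition}\label{prop.SpreadTwo}
Let $R$ be any regular local ring. Conjecture~\ref{conj.Skoda} holds for every ideal of analytic spread two that has a principalization.
\end{proposition}

\begin{proof}
As above, we may assume that the ideal is $J=(f_1,f_2)$. A principalization $Y$ of $J$ admits a map $\nu:Y\to W$ to the blowup $W$ of $J$. Put $\cF=\nu_*\omega_Y$ and $L=J\cO_W$. The projection formula gives $H^0(W,\cF\otimes L^n)=\adj{J^n}$. The Leray spectral sequence embeds $H^1(W,\cF)$ in $H^1(Y,\omega_Y)=0$. Proposition~\ref{prop.BE} with $\ell=2$ and $n=1$ now yields $\adj{J^{k+1}}=J^k\adj{J}$ for all $k\geq 1$.
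\end{proof}

\section{Subadditivity}

\subsection{A derived form of subadditivity}

Like the Brian\c{c}on-Skoda theorem in \cite{MMRS}, subadditivity has a version in the derived category that needs no vanishing theorem. It rests on the perfectness of proper pushforwards over a regular ring, which also underlies the splitting argument of Bhatt used in \cite[Section 5]{MMRS}. The map below takes the place of the restriction to the diagonal in \cite{DEL}, and it does not require a base field.

\begin{lemma}\label{lem.DerivedSubadditive}
Let $Y$ be a principalization of both $I_1$ and $I_2$. There is a map
\[
\RG(Y,I_1I_2\omega_Y)\to\RG(Y,I_1\omega_Y)\Lotimes_R\RG(Y,I_2\omega_Y)
\]
in $D(R)$ that becomes the canonical isomorphism $K\to K\otimes_KK$ after tensoring with $K$.
\end{lemma}

\begin{proof}
Put $L_i=I_i\cO_Y$ and consider the cup product
\[
\RG(Y,L_1^{-1})\Lotimes_R\RG(Y,L_2^{-1})\to\RG(Y,L_1^{-1}\otimes L_2^{-1}).
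\]
Over $K$ this is the multiplication map of $K$. All three complexes are perfect because $R$ is regular, so $\mathbb{R}\Hom_R(-,R)$ commutes with the tensor product on the left. Apply this functor. By Grothendieck duality it takes $\RG(Y,L^{-1})$ to $\RG(Y,L\otimes\omega_Y)$ for every line bundle $L$.
\end{proof}

\begin{theorem}\label{thm.SubadditiveThree}
If $R$ is excellent and $\dim R\leq 3$, then $\adj{I_1I_2}\subseteq\adj{I_1}\,\adj{I_2}$ for all nonzero ideals $I_1,I_2$.
\end{theorem}

\begin{proof}
By Lemma~\ref{lem.Exists} the product $I_1I_2$ has a principalization $Y$, and $Y$ then principalizes both factors. By Theorem~\ref{thm.VanishingThree}, the target of the map in Lemma~\ref{lem.DerivedSubadditive} is $\adj{I_1}\Lotimes_R\adj{I_2}$. Taking $H^0$ and multiplying gives an $R$-linear map
\[
\adj{I_1I_2}\to\adj{I_1}\otimes_R\adj{I_2}\to\adj{I_1}\,\adj{I_2}
\]
that induces the identity of $K$. Such a map of ideals is an inclusion.
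\end{proof}

\subsection{Failure in dimension at least four}

The hypothesis of the next theorem holds when $R$ has characteristic $p$, and also when $R$ is unramified of mixed characteristic.

\begin{theorem}\label{thm.NotSubadditive}
Let $(R,\m)$ be a regular local ring of dimension $d\geq 4$, and assume that a prime number $p$ lies in $zR$ for some $z\in\m\setminus\m^2$. For every $n\geq 1$ there is a two-generated ideal $I$ such that
\[
\adj{I\m^n}\not\subseteq\m\,\adj{I}.
\]
If $n\geq d$, then in particular $\adj{I\m^n}\not\subseteq\adj{I}\;\adj{\m^n}$.
\end{theorem}

\begin{proof}
The order valuation of $R$ has log discrepancy $d$, so $\adj{\m^n}\subseteq\m$ for $n\geq d$. The last assertion therefore follows from the first.

Extend $z$ to a regular system of parameters and use the notation of Sections~\ref{subsec.Plane} and \ref{subsec.Lift}, with $r$ so large that $\rho\geq n$. Let $\fb\subseteq\bF_p[X_0,X_1,X_2]$ be the homogeneous ideal of $Z\setminus\{P_0\}$. Among the forms in $\fb$ that do not vanish at $P_0$, choose one of least degree $e$, and let $\gamma$ be a lift of it. By minimality and by Lemma~\ref{lem.CB},
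\begin{equation}\label{eq.Separator}
\fb\subseteq(X_0^e,X_1,X_2)\qquad\text{and}\qquad \delta+n-3\leq e-1.
\end{equation}
Fix a multiple $N$ of $p+1$ with $N>e$. For a large integer $M$, specified below, set
\[
I=\big(z^Nb^{2N/(p+1)}\gamma,\ \gamma^{MN}\big),\qquad a=M(N-1),\qquad h=\gamma^{a+1}.
\]

We first show that $h\in\adj{I\fx^n}$, so that $h\in\adj{I\m^n}$. Let $v$ be a prime divisor, and note that $e\,v(\fx)\leq v(\gamma)$. If $v(\gamma)=0$, then $v(I\fx^n)=0$ and there is nothing to check. If $v(\gamma)>0$, average the values of the two generators of $I$ with weights $\frac1N$ and $1-\frac1N$. Using Lemma~\ref{lem.LC} and \eqref{eq.Separator}, we get
\begin{align*}
v(I\fx^n)&\leq v(z)+\tfrac{2}{p+1}v(b)+\big(a+\tfrac1N\big)v(\gamma)+n\,v(\fx)\\
&\leq A_R(v)+(e-1)v(\fx)+\big(a+\tfrac1N\big)v(\gamma)\\
&\leq A_R(v)+v(h)-\big(\tfrac1e-\tfrac1N\big)v(\gamma)\ <\ A_R(v)+v(h).
\end{align*}

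Next, $R_1=R/zR$ is a regular local ring of characteristic $p$. We regard it as an $\bF_p[X_0,X_1,X_2]$-algebra via $X_i\mapsto x_i$. We claim that
\begin{equation}\label{eq.Contain}
\adj{I}R_1\subseteq\gamma^a\,\fb R_1.
\end{equation}
The completion of $R_1$ is a power series ring over $\Bbbk$ in the $x_i$ and $y_i$, and $\fb$ defines a geometrically reduced union of lines through the origin. Hence $\fb R_1$ is a radical ideal whose minimal primes have height two.

Let $Q$ be a minimal prime of $\gamma R_1$ or of $\fb R_1$. Let $\kappa\in\{1,2\}$ be its height, and let $o$ be the order valuation of $(R_1)_Q$. Then $o(\gamma)\geq 1$. There are only finitely many such $Q$, so we may choose $M$ such that, for all of them,
\[
\zeta:=\big(M-\tfrac1N\big)o(\gamma)-\tfrac{2}{p+1}o(b)\ \geq\ \max\{o(\gamma),o(b)\}.
\]
The localization of $R$ at the preimage of $Q$ has a regular system of parameters $z,s_1,\dots,s_\kappa$. Let $v$ be the monomial valuation with $v(z)=\zeta$ and $v(s_i)=1$. For $f\in R$ we have $\min\{o(f),\zeta\}\leq v(f)\leq o(f)$. So $v$ agrees with $o$ on $\gamma$ and on $b$, and both generators of $I$ have value $MN\,o(\gamma)$. Since $A_R(v)=\zeta+\kappa$, every $f\in\adj{I}$ satisfies
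\[
o(f)\geq v(f)>\big(a+\tfrac1N\big)o(\gamma)+\tfrac{2}{p+1}o(b)-\kappa.
\]
When $\kappa=1$ this gives $o(f)\geq a\,o(\gamma)$. Thus the image of $f$ in $R_1$ is $\gamma^af'$ for some $f'\in R_1$. When $\kappa=2$, the prime $Q$ contains the ideal of a closed point of $Z$, and hence contains $p+1$ of the $c_\lambda$. So $o(b)\geq p+1$, and the inequality gives $o(f')>0$. Therefore $f'$ lies in every minimal prime of $\fb R_1$, which proves \eqref{eq.Contain}.

Finally, pass to the discrete valuation ring $D=R/(x_1,x_2,z,y_1,\dots,y_{d-4})$, in which $\gamma D=x_0^eD$. By \eqref{eq.Separator} and \eqref{eq.Contain}, $\adj{I}D\subseteq\gamma^{a+1}D=hD$. Since $hD\neq 0$, it follows that $h\notin\m\adj{I}$.
\end{proof}

The proof of Theorem~\ref{thm.Main} sees only the lowest order terms of an adjoint. The proof above needs all of it modulo $z$, and this is where we used that $R/zR$ has characteristic $p$.

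\begin{question}\label{q.Ramified}
Does subadditivity fail in every ramified regular local ring of dimension at least four?
\end{question}

\smallskip
\noindent{\footnotesize For \cite{EL} we refer to the arXiv preprint of that title; the volume named in its entry is unconfirmed. It is cited only for attribution, and no proof above depends on it.}

\end{document}
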